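\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\renewcommand{\L}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\let\phi=\varphi
\allowdisplaybreaks

\begin{document}

\title[Motion of dislocation junctions]{On the motion of dislocation junctions in three dimensions: Anisotropic linearized elasticity}
\author{Claude}
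\date{Autonomous unpublished manuscript}

\begin{abstract}
Dislocation loops gliding on finitely many intersecting planes of an anisotropic elastic crystal are considered. They move against a local ($L^2$) drag under the regularized Peach-Koehler force, a core energy and an applied stress. It is shown that this non-local evolution converges to a line-tension flow as the regularization radius tends to zero, also when the loops are in contact. In the limit, two loops can share a segment, a junction, which zips and unzips according to a force balance at its end points. No such rule is built into the model.

Weak solutions exist for all times. All of them converge, for well-prepared initial data, as long as the limiting network remains regular. The core energy is taken to be of the same order as the elastic energy, but may be an arbitrarily small multiple of it.

The main tool is a lower bound for logarithmically divergent quadratic functionals which requires neither positivity of the kernel nor separation of the dislocations.
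\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Metals deform plastically because dislocations glide, and they harden because dislocations on different planes obstruct each other. The principal obstacles are junctions. Two lines which attract each other zip together along the intersection of their glide planes, and a finite stress is needed to pull them apart. Since the work of Saada \cite{Saada}, junctions have been described by the line-tension model: every free arc moves by its curvature, and the tensions of the three arcs at an end point of the junction are in balance. See \cite{DF} for this model and \cite{SKP} for simulations with the full elastic interaction. The purpose of this article is to derive the model from elasticity.

On the level of energies, line tension is obtained by $\Gamma$-convergence in \cite{GM,CGM} for one slip plane and in \cite{CGO} for dilute networks in three dimensions. For the dynamics in one plane, convergence to motion by curvature is known from \cite{DFM,DKP} for sharp fronts and from \cite{PV} for the Peierls-Nabarro model. These dynamical results rest on a comparison principle, which is not available when several planes interact. In three dimensions, Hudson \cite{Hudson} proved existence at a fixed regularization radius for a dissipation of $H^1$-type. Fonseca, Ginster and Wojtowytsch \cite{FGW} showed in simplified elasticity that the self-force on a smooth embedded curve approaches its curvature (see also \cite{vM}). They deduced convergence of the $L^2$-gradient flow, assuming that it exists and stays uniformly regular, and short-time convergence for an $H^1$-dissipation. Their list of open problems includes realistic elasticity, glide, applied stresses, and contact between dislocations, where the expansion of the force breaks down. We know of no earlier convergence result for dynamics with junctions.

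We consider slipped regions $A_i$ in planes $P_i\subset\R^3$. The boundary of $A_i$ is a dislocation with Burgers vector $b_i$. The energy is
\[
\E_\eps(A)=\frac{W_\eps(A)}{|\log\eps|}+\sum_i\int_{\partial A_i}\phi_i(\tau)\d\H^1,
\]
where $W_\eps$ is the elastic energy of the dislocation density mollified at scale $\eps$, as in \cite{CAWB,Hudson}, $\tau$ is the unit tangent, and $\phi_i$ is a core energy. Each curve moves in its own plane by the $L^2$-gradient flow of $\E_\eps$, with an orientation-dependent drag $m_i$ and an applied force $g_i$. Curves in different planes are coupled only through the stress field.

We show that this flow has weak solutions for all times (Theorem \ref{thm:existence}) and identify their limit as $\eps\to0$ (Theorem \ref{thm:main}). Let $\Phi_i$ be the sum of $\phi_i$ and the prelogarithmic energy factor of $b_i$. In the limit, the free arcs have normal velocity $v_i$ with
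\[
m_iv_i=g_i-\varkappa_{\Phi_i},
\]
where $\varkappa_{\Phi_i}$ is the anisotropic curvature. A segment of $P_i\cap P_j$ shared by two loops remains bound, and its end points move in such a way that
\[
\nabla\Phi_i(u_i)\cdot e+\nabla\Phi_j(u_j)\cdot e=\text{line energy of the junction}.
\]
Here $e$ is the direction of the junction and $u_i,u_j$ are the directions of the free arcs. In particular, loops in contact do not follow independent curvature flows. The theorem holds as long as the limiting network is regular. Nothing is assumed about the regularity, separation or topology of the solutions for $\eps>0$. The two hypotheses on the material are stability conditions for straight dislocations. They hold for all isotropic materials with Poisson ratio in $(-1,\frac12)$ if the Burgers vectors are shortest lattice vectors. The core energy is kept fixed as $\eps\to0$; this restriction is discussed in Section \ref{sec:discussion}.

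Near the end of a junction all scales between $\eps$ and $1$ interact, and we make no attempt to expand the force there. We use instead the relative energy method of Fischer, Hensel, Laux and Simon \cite{FHLS} (see also \cite{HL,LSU}). The difficulty is that one has to bound the error in the first variation of a non-local energy \emph{linearly} by the excess energy. We observe that such a bound is itself a lower bound for another quadratic functional, whose kernel has no sign. Theorem \ref{thm:lower} reduces every lower bound of this kind to the case of a single straight line. As in \cite{CGM}, the reason is that a curve of finite length can be complicated on few scales only. We measure the complexity by a non-monotonicity functional in the spirit of \cite{CKN}.

Section \ref{sec:notation} fixes the notation, and Section \ref{sec:energy} introduces the energy and its variation. The asymptotic estimates are proved in Section \ref{sec:asymptotics} and applied to the evolution in Section \ref{sec:evolution}. Section \ref{sec:discussion} describes what remains open. The two appendices contain the constructions of weak solutions and of calibrations.

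\section{Notations and Preliminaries}\label{sec:notation}

{\bf Slip planes.} We fix distinct affine planes $P_1,\dots,P_N\subset\R^3$, no three of which contain a common line, and use the following notation.

\medskip
\begin{tabular}{l|l}
$n_i$, $b_i$ & unit normal and Burgers vector of $P_i$\\
$\Pi_i$, $S_i$ & the linear plane $n_i^\perp$ and its unit circle\\
$p^\perp$ & $p\wedge n_i$ for $p\in\Pi_i$\\
$\curl_iX$ & $n_i\cdot\curl X$, which depends only on the tangential part of $X|_{P_i}$\\
$\ell_{ij}$, $e$ & the line $P_i\cap P_j$, if it exists, and a unit vector along it\\
$\Lambda_i$ & union of the lines $\ell_{ij}$ contained in $P_i$\\
$L_VX$ & $(V\cdot\nabla)X+(\nabla V)^TX$\\
$[0,t_*]$ & time interval
\end{tabular}

\medskip
A vector field $V$ on $\R^3$ is called \emph{tangential} if $V(P_i)\subset\Pi_i$ for all $i$. On $\ell_{ij}$, such a field is parallel to $e$.

{\bf Configurations.} A \emph{configuration} $(\chi,\omega)$ consists of functions $\chi_i\in L^1(P_i;\{0,1\})$ and finite non-negative measures $\omega_i$ on $P_i\times S_i$ such that
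\begin{equation}\label{eq:stokes}
T_i(X):=\int X(x)\cdot\tau\d\omega_i(x,\tau)=\int_{P_i}\chi_i\curl_iX\d\H^2
\end{equation}
for all compactly supported Lipschitz fields $X$. Its \emph{mass} is $M:=\sum_i\omega_i(P_i\times S_i)$. Thus $\chi_i$ has finite perimeter, $T_i$ is the divergence-free vector measure given by its oriented boundary, and $|T_i|$ is bounded by the spatial marginal of $\omega_i$. Bounded open sets $A_i\subset P_i$ with Lipschitz boundary define a configuration through $\chi_i=1_{A_i}$ and $\omega_i=\H^1|_{\partial A_i}\otimes\delta_{\tau(x)}$, where $\tau^\perp$ is the exterior normal. More general $\omega_i$ allow for pieces of curve which cancel in $T_i$.

If $V\in C^1_c(P_i;\Pi_i)$ and $X\in C^1$, then $L_VX\cdot\tau=\curl_iX\;V\cdot\tau^\perp+\tau\cdot\nabla(V\cdot X)$. Therefore
\begin{equation}\label{eq:cartan}
T_i(L_VX)=\int\curl_iX\;V\cdot\tau^\perp\d\omega_i .
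\end{equation}

{\bf Straight dislocations.} A \emph{straight dislocation} is a triple $(x,k,\tau)$ of a point $x$, a multiplicity $k\in\{-1,0,1\}^N\setminus\{0\}$ and a unit vector $\tau$, such that $x\in P_i$ and $\tau\in\Pi_i$ whenever $k_i\ne0$. Either $k$ has one non-zero entry and we call the dislocation \emph{single}, or it has two, $x\in\ell_{ij}$, $\tau=\pm e$, and we call it \emph{double}.

{\bf Regular networks.} Bounded open sets $A_i\subset P_i$ with Lipschitz boundaries $\Gamma_i$ form a \emph{regular network} if no point of $\Gamma:=\bigcup_i\Gamma_i$ lies on three planes and every $x\in\Gamma$ is of one of the following types.
\begin{enumerate}
\item \emph{Free point:} $x$ lies on only one $\Gamma_i$, which is smooth near $x$. If $x\in\Lambda_i$, then $\Gamma_i$ is transversal to $\Lambda_i$ at $x$, and we call $x$ a \emph{crossing}.
\item \emph{Junction point:} near $x$, two curves $\Gamma_i$ and $\Gamma_j$ coincide with $\ell_{ij}$.
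\item \emph{Node:} near $x\in\ell_{ij}$, each of $\Gamma_i,\Gamma_j$ consists of the same ray of $\ell_{ij}$ ending at $x$, and of a smooth arc leaving $x$ transversally to $\ell_{ij}$.
\end{enumerate}
At every point other than a node, the network determines a straight dislocation $(x,k,\tau)$, up to a simultaneous change of sign of $k$ and $\tau$.

\section{Elastic energy and Peach-Koehler force}\label{sec:energy}

\subsection{The elastic energy}

Let $\C$ be a symmetric positive semi-definite linear map on $\R^{3\times3}$ which is positive on matrices of rank one. This includes every positive definite anisotropic elasticity tensor, as well as the choice $\C=\mathrm{id}$ of \cite{FGW}. Fix $\rho\in C_c^\infty(B_1)$ with $\int\rho=1$, and put $\rho_\eps=\eps^{-3}\rho(\cdot/\eps)$ and $\check\rho_\eps(x)=\rho_\eps(-x)$. With the curl acting on rows, the elastic energy is
\[
W_\eps(\chi):=\min\Big\{\frac12\int_{\R^3}\C\beta:\beta\d x\ \Big|\ \beta\in L^2,\ \curl\beta=\rho_\eps*\sum_ib_i\otimes T_i\Big\}.
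\]
The following representation is classical, cf.\ \cite{Hudson}.

\begin{lemma}\label{lem:kernel}
There are matrix functions $K_{bb'}=K_{b'b}^T$ on $\R^3\setminus\{0\}$, bilinear in $b,b'\in\R^3$, which are smooth, even and homogeneous of degree $-1$, such that
\begin{equation}\label{eq:W}
W_\eps(\chi)=\frac12\sum_{i,j}\iint\d T_i(x)\cdot K^\eps_{ij}(x-y)\d T_j(y).
\end{equation}
Here $K_{ij}:=K_{b_ib_j}$ and $K_{ij}^\eps:=\rho_\eps*\check\rho_\eps*K_{ij}$. The matrix $K_{bb}(x)$ is positive semi-definite.
\end{lemma}

\begin{proof}
For $\xi\neq0$, let $Q_\xi(\cdot,\cdot)$ be the bilinear form of $B\mapsto\min_{a\in\R^3}\C(B+a\otimes\xi):(B+a\otimes\xi)$. The minimizer is unique, linear in $B$ and smooth in $\xi$. Hence
\[
w\cdot\widehat K_{bb'}(\xi)w':=|\xi|^{-4}\,Q_\xi\big(b\otimes(\xi\wedge w),\,b'\otimes(\xi\wedge w')\big)
\]
defines a smooth, even symbol of degree $-2$. As $\xi\cdot\widehat T_j=0$, the constraint on $\beta$ means that
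\[
\widehat\beta=\mathrm i\,\widehat\rho(\eps\xi)\,|\xi|^{-2}\sum_jb_j\otimes(\xi\wedge\widehat T_j)+a(\xi)\otimes\xi
\]
for some $a$. Minimizing in $a(\xi)$ and using Plancherel's theorem gives \eqref{eq:W}. In polar coordinates, Fourier inversion reads $K_{bb'}(x)=\frac1{8\pi^2|x|}\int_{S^2\cap x^\perp}\widehat K_{bb'}\d\H^1$, which implies the other assertions.
\end{proof}

\subsection{The line-tension energy}

The function $\psi(b,p):=p\cdot K_{bb}(p)p\geq0$ is quadratic in $b$, and even and $1$-homogeneous in $p$. For a unit vector $\tau$, it equals $\frac1{8\pi^2}\int_{S^2\cap\tau^\perp}\tau\cdot\widehat K_{bb}\tau\d\H^1$. This is the prelogarithmic energy factor of a straight line with Burgers vector $b$ and direction $\tau$.

The core energies $\phi_i:\Pi_i\to\R$ are even, $1$-homogeneous, and smooth and positive away from $0$. We set
\[
\E_\eps(\chi,\omega):=\frac{W_\eps(\chi)}{|\log\eps|}+\sum_i\int\phi_i(\tau)\d\omega_i,
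\qquad
\Phi(k,p):=\psi\Big(\sum_ik_ib_i,p\Big)+\sum_i\phi_i(k_ip).
\]
The \emph{line-tension energy} of a regular network is $\E(A):=\int_\Gamma\Phi(k,\tau)\d\H^1$. For single and double dislocations we write
\[
\Phi_i(p):=\psi(b_i,p)+\phi_i(p),\qquad\Phi_{ij}^\pm:=\psi(b_i\pm b_j,e)+\phi_i(e)+\phi_j(e).
\]
The parallelogram law gives
\begin{equation}\label{eq:parallelogram}
\Phi_{ij}^++\Phi_{ij}^-=2\big(\Phi_i(e)+\Phi_j(e)\big).
\end{equation}
The following hypotheses are in force from now on.
\begin{itemize}
\item[(H1)] The functions $\phi_i$ and $\Phi_i$ are uniformly convex, i.e., at every $\tau\in S_i$ their second derivatives in direction $\tau^\perp$ are positive.
\item[(H2)] For every line $\ell_{ij}$, we have $|\Phi_i(e)-\Phi_j(e)|\leq\min\{\Phi^+_{ij},\Phi_{ij}^-\}$.
\end{itemize}
The first says that a straight line gains no energy by forming zigzags. The second is Frank's rule: a single dislocation along $\ell_{ij}$ gains no energy by splitting into a single and a double one. A consequence of (H1) is
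\begin{equation}\label{eq:convex}
\Phi_i(\tau)-\nabla\Phi_i(\tau')\cdot\tau\geq c\,|\tau-\tau'|^2\qquad\text{for }\tau,\tau'\in S_i .
\end{equation}

\begin{remark}\label{rem:isotropic}
For an isotropic material with shear modulus $\mu$ and Poisson ratio $\nu\in(-1,\frac12)$, one has $\psi(b,\tau)=c_\nu(|b|^2-\nu(b\cdot\tau)^2)$ with $c_\nu=\frac\mu{4\pi(1-\nu)}$, see \cite{HirthLothe}. For $b_i\in\Pi_i$, the second derivative in (H1) is $c_\nu\big((1-2\nu)|b_i|^2+3\nu(b_i\cdot\tau)^2\big)>0$. Suppose also that the $b_i$ are shortest non-zero vectors of a lattice. If $b_i\neq\pm b_j$, then
\[
|\psi(b_i,e)-\psi(b_j,e)|\leq c_\nu|\nu|\,|b_i|^2\leq c_\nu\min\{1,1-\nu\}\,|b_i|^2\leq\psi(b_i\pm b_j,e),
\]
and otherwise the left-hand side vanishes. Thus (H1) and (H2) hold for all uniformly convex core energies, however small.
\end{remark}

\subsection{Variation of the energy}

Let $U_i:=\sum_jK_{ij}^\eps*T_j$, a smooth field. By \eqref{eq:stokes} and \eqref{eq:W}, the derivative of $W_\eps$ with respect to $\chi_i$ is $\curl_iU_i$. This is the resolved stress $b_i\cdot(\check\rho_\eps*\C\beta)n_i$ of the optimal strain. The renormalized Peach-Koehler force in the glide direction $\tau^\perp$ is therefore
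\[
F_i^{PK,\eps}:=-|\log\eps|^{-1}\curl_iU_i .
\]
For a smooth, compactly supported tangential field $V$, we define
\begin{gather*}
\delta W_\eps[V]:=\sum_i\int\curl_iU_i\;V\cdot\tau^\perp\d\omega_i,\\
\delta\E_\eps[V]:=\frac{\delta W_\eps[V]}{|\log\eps|}+\sum_i\int\nabla\phi_i(\tau)\cdot\nabla V\tau\d\omega_i .
\end{gather*}
By \eqref{eq:cartan}, $\delta W_\eps[V]=\sum_iT_i(L_VU_i)$. Symmetrizing in $(i,x)$ and $(j,y)$, we find that $\delta W_\eps[V]$ is given by the right-hand side of \eqref{eq:W} with $K^\eps_{ij}(x-y)$ replaced by
\begin{equation}\label{eq:Jeps}
\big((V(x)-V(y))\cdot\nabla\big)K^\eps_{ij}(x-y)+\nabla V(x)^TK^\eps_{ij}(x-y)+K^\eps_{ij}(x-y)\nabla V(y).
\end{equation}
Near a point $z$ this is approximated by $K^V_{ij}(z,x-y)$, where
\[
K^V_{ij}(z,w):=\big((\nabla V(z)w)\cdot\nabla\big)K_{ij}(w)+\nabla V(z)^TK_{ij}(w)+K_{ij}(w)\nabla V(z).
\]
For a straight dislocation with total Burgers vector $b=\sum_ik_ib_i$, we have
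\begin{equation}\label{eq:symbols}
\begin{aligned}
\sum_{i,j}k_ik_j\,\tau\cdot K_{ij}(\tau)\tau&=\psi(b,\tau),\\
\sum_{i,j}k_ik_j\,\tau\cdot K^V_{ij}(x,\tau)\tau&=\nabla_p\psi(b,\tau)\cdot\nabla V(x)\tau .
\end{aligned}
\end{equation}

\section{Asymptotic expansions}\label{sec:asymptotics}

In this section $(\chi,\omega)$ is an arbitrary configuration, and the constants do not depend on it.

\subsection{Decomposition into scales}

Fix non-negative functions $\zeta\in C_c^\infty(B_1)$ and $\eta\in C_c^\infty((1,2))$ with $\int_{\R^3}\zeta=1$ and $\int\eta(s)\frac{\d s}s=1$. For $z\in\R^3$ and $r>0$, let $\zeta_{z,r}(x):=\zeta(\frac{x-z}r)$ and
\[
M_{z,r}:=\sum_i\omega_i\big(B_{4r}(z)\times S_i\big),\qquad
a_{z,r}:=\sum_i\min_{c\in\{0,1\}}\int_{P_i\cap B_{4r}(z)}|\chi_i-c|\d\H^2 .
\]
Fubini's theorem and the relative isoperimetric inequality in a disk give
\begin{equation}\label{eq:iso}
\int_{\R^3}M_{z,r}\frac{\d z}{r^3}=CM,\qquad a_{z,r}\leq C\min\{r,M_{z,r}\}^2 .
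\end{equation}

\begin{lemma}\label{lem:onescale}
Let $J(x,y)$ be a $C^2$ matrix function supported in $\{|x-z|\leq r,\ |x-y|\leq2r\}$, with $|\nabla_x^a\nabla_y^bJ|\leq r^{-1-a-b}$ for $a,b\in\{0,1\}$. Then
\[
\Big|\iint\d T_i(x)\cdot J(x,y)\d T_j(y)\Big|\leq C\min\Big\{r,\frac{M_{z,r}^2}r\Big\}\leq CM_{z,r}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:stokes} in both variables. Constants may be subtracted from $\chi_i$ and $\chi_j$, since $J$ has compact support. The integral is then at most $Cr^{-3}a_{z,r}^2$, and we use \eqref{eq:iso}.
\end{proof}

By a \emph{kernel} we mean a family of matrix functions $H_{ij}(z,t,w)$ which are even and homogeneous of degree $-1$ in $w$, continuous in $(z,t)\in\R^3\times[0,t_*]$ with values in $C^2(S^2)$, and independent of $(z,t)$ for large $|z|$. The parameter $t$ is usually suppressed. We define
\begin{gather*}
I_{z,r}[H]:=\frac12\sum_{i,j}\iint\zeta_{z,r}(x)\,\eta\Big(\frac{|x-y|}r\Big)\d T_i(x)\cdot H_{ij}(z,x-y)\d T_j(y),\\
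I^\eps[H]:=\frac1{|\log\eps|}\int_\eps^1\int_{\R^3}I_{z,r}[H]\,\frac{\d z}{r^3}\frac{\d r}r .
\end{gather*}

\begin{proposition}\label{prop:scales}
For $0<\eps<\frac12$ and every smooth, compactly supported tangential field $V$,
\[
\Big|\frac{W_\eps}{|\log\eps|}-I^\eps[K]\Big|+\Big|\frac{\delta W_\eps[V]}{|\log\eps|}-I^\eps[K^V]\Big|\leq C\,\frac{M+M^2}{|\log\eps|},
\]
where $C$ depends on $V$ only through $\|V\|_{C^2}$.
\end{proposition}

\begin{proof}
Let $J(x,y)$ be either $K^\eps_{ij}(x-y)$ or \eqref{eq:Jeps}, and let $H$ be $K_{ij}$ or $K^V_{ij}$ accordingly. We have $|\nabla^aK_{ij}^\eps(w)|\leq C(|w|+\eps)^{-1-a}$, and $|\nabla^a(K^\eps_{ij}-K_{ij})(w)|\leq C\eps|w|^{-2-a}$ for $|w|\geq\eps$. Together with Taylor's formula for $V$, this shows for $a,b\in\{0,1\}$ that
\begin{align*}
|J|&\leq C&&\text{if }|x-y|\geq1,\\
|\nabla_x^a\nabla_y^bJ|&\leq C\eps^{-1-a-b}&&\text{if }|x-y|\leq2\eps,\\
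\big|\nabla_x^a\nabla_y^b\big(J-H(z,x-y)\big)\big|&\leq C\Big(\frac\eps r+r\Big)r^{-1-a-b}&&\text{if }|x-z|\leq r\leq|x-y|\leq2r,
\end{align*}
the last for $\eps\leq r\leq1$. Now write
\[
1=\eta_0\Big(\frac{|x-y|}\eps\Big)+\int_\eps^1\eta\Big(\frac{|x-y|}r\Big)\frac{\d r}r+\eta_\infty(|x-y|),
\]
where $\eta_0$ is smooth, $\eta_0=1$ on $[0,1]$, $\eta_0=0$ on $[2,\infty)$, and $\eta_\infty=1-\eta_0$. The last term contributes $O(M^2)$ to the double integral of $J$. In the other terms we insert $1=\int\zeta_{z,r}(x)r^{-3}\d z$, with $r=\eps$ in the first, and apply Lemma \ref{lem:onescale} and \eqref{eq:iso}. The first term contributes $O(M)$. Replacing $J$ by $H$ in the middle term costs at most $CM\int_\eps^1(\frac\eps r+r)\frac{\d r}r\leq CM$.
\end{proof}

\begin{proposition}\label{prop:recovery}
If $A$ is a regular network, then $\E_\eps(A)\to\E(A)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
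The integral $\int\eta(|x-y|/r)K_{ij}(x-y)\d T_j(y)$ is bounded uniformly in $x$ and $r$. If $x\in\Gamma$ is not a node, it converges to $2k_jK_{ij}(\tau)\tau$ as $r\to0$. By dominated convergence and \eqref{eq:symbols}, $\int I_{z,r}[K]r^{-3}\d z\to\int_\Gamma\psi(\sum_ik_ib_i,\tau)\d\H^1$. Proposition \ref{prop:scales} concludes the proof.
\end{proof}

\subsection{Reduction to straight dislocations}

The next theorem is the main result of this section. We stress that the kernel need not be positive in any sense.

\begin{theorem}\label{thm:lower}
Let $H$ be a kernel. Let $h_i(x,t,p)$ be continuous on $P_i\times[0,t_*]\times\Pi_i$, convex and positively $1$-homogeneous in $p$, and independent of $(x,t)$ for large $|x|$. Assume that
\begin{equation}\label{eq:pointwise}
\sum_{i,j}k_ik_j\,\tau\cdot H_{ij}(x,t,\tau)\tau+\sum_{i:\,k_i\neq0}h_i(x,t,k_i\tau)\geq0
\end{equation}
for all $t$ and all straight dislocations $(x,k,\tau)$. Then, as $\eps\to0$,
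\[
I^\eps[H]+\sum_i\int h_i(x,t,\tau)\d\omega_i\geq-o(1)\,M,
\]
where $o(1)$ depends neither on $t$ nor on the configuration.
\end{theorem}

\begin{proof}
Let $\pi_i$ be the orthogonal projection onto $P_i$, and set
\[
Q_{z,r}:=I_{z,r}[H]+\sum_i\int\zeta_{z,r}(x)\,h_i(\pi_iz,\tau)\d\omega_i .
\]

{\bf Step 1. A rough bound.} Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int\zeta_{z,r}\,h_i(\pi_iz,\tau)\d\omega_i\geq h_i\Big(\pi_iz,\int\zeta_{z,r}\d T_i\Big).
\end{equation}
By \eqref{eq:stokes}, the right-hand side is at least $-Ca_{z,r}/r$. With \eqref{eq:iso} and Lemma \ref{lem:onescale} we obtain
\begin{equation}\label{eq:rough}
Q_{z,r}\geq-C\min\{r,M_{z,r}^2/r\}\geq-CM_{z,r}.
\end{equation}

{\bf Step 2. Two defects which are summable over the scales.} The first defect measures how far the $\chi_i$ are from half-planes:
\[
\alpha_{z,r}:=\frac1{r^3}\sum_i\Big|\Big\{(y,y')\in(P_i\cap B_{4r}(z))^2\ \Big|\ \chi_i(y)=\chi_i(y')\neq\chi_i\big(\tfrac{y+y'}2\big)\Big\}\Big|,
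\]
where $|\cdot|$ is four-dimensional Lebesgue measure. For the second, choose $C_0$ such that if two non-parallel planes $P_i,P_j$ meet $\overline{B_{3r}(z)}$, then all points of $B_{4r}(z)$ are within distance $C_0r$ of $\ell_{ij}$. Summing over all the lines $\ell=\ell_{ij}$, we put
\[
\alpha'_{z,r}:=\sum_\ell\sum_i\int_{B_{4r}(z)\cap\{\dist(x,\ell)\leq C_0r\}}\frac{\dist(x,\ell)}r\d\omega_i .
\]
We claim that
\begin{equation}\label{eq:carleson}
\int_0^\infty\int_{\R^3}(\alpha_{z,r}+\alpha'_{z,r})\frac{\d z}{r^3}\frac{\d r}r\leq CM .
\end{equation}
For $\alpha'$, this follows from Fubini's theorem and $\int_{d/C_0}^\infty\frac dr\frac{\d r}r=C_0$ for $d>0$. For $\alpha$, write $y=x-w$ and $y'=x+w$. The function
\[
|\chi_i(x+w)-\chi_i(x)|+|\chi_i(x)-\chi_i(x-w)|-|\chi_i(x+w)-\chi_i(x-w)|
\]
equals $2$ if $\chi_i(y)=\chi_i(y')\neq\chi_i(x)$, and $0$ otherwise. Its integral over $x\in P_i$ is $2|w|(\Theta_i(w)-\Theta_i(2w))$, where
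\[
\Theta_i(w):=|w|^{-1}\|\chi_i(\cdot+w)-\chi_i\|_{L^1}\in[0,M].
\]
Integration over $|z-x|<4r$ and $r>|w|/4$ produces a factor $C|w|^{-3}$. Hence the contribution of $\alpha$ to \eqref{eq:carleson} is at most
\[
C\sum_i\int_{S_i}\int_0^\infty\big(\Theta_i(su)-\Theta_i(2su)\big)\frac{\d s}s\d\H^1(u).
\]
The inner integral telescopes and is at most $M\log2$.

{\bf Step 3. The estimate in one ball.} We show that for every $\delta>0$ there are $r_\delta,C_\delta>0$ such that
\begin{equation}\label{eq:oneball}
Q_{z,r}\geq-\delta M_{z,r}-C_\delta(\alpha_{z,r}+\alpha'_{z,r})\qquad\text{for }r\leq r_\delta .
\end{equation}
Otherwise there are configurations, times $t_n$, points $z_n$ and radii $r_n\to0$ for which
\[
Q_n<-\delta M_n-n(\alpha_n+\alpha_n').
\]
All four quantities scale like a length. We rescale $B_{r_n}(z_n)$ to $B_1$ and keep the notation. By \eqref{eq:rough}, we then have $\delta/C\leq M_n\leq C/\delta$ and $\alpha_n+\alpha_n'\to0$. In particular $Q_n\leq-\delta^2/C$.

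Only the planes which meet $\overline{B_3}$ contribute to $Q_n$. Along a subsequence, their indices form a fixed set $\mathcal I$, and the following convergences hold. The rescaled planes converge. For $i\in\mathcal I$ the functions $\chi^n_i$, translated into the limit planes, converge in $L^1_{\rm loc}$ inside $B_4$ to functions $\chi_i^\infty$ with boundaries $T_i^\infty$. The coefficients $H(z_n,t_n,\cdot)$ and $h_i(\pi_iz_n,t_n,\cdot)$ converge uniformly on the unit sphere and on $S_i$ to limits $H^\infty$ and $h^\infty_i$. Since the masses are bounded, \eqref{eq:jensen} yields
\begin{equation}\label{eq:limitQ}
\liminf_{n\to\infty}Q_n\geq I_{0,1}[H^\infty](T^\infty)+\sum_{i\in\mathcal I}h^\infty_i\Big(\int\zeta\d T_i^\infty\Big).
\end{equation}
We claim that there are a line $\ell$ with direction $\tau$ and numbers $k_i\in\{-1,0,1\}$ such that $T_i^\infty=k_i\tau\,\H^1|_\ell$ in $B_4$ for all $i\in\mathcal I$. There is nothing to prove if $\mathcal I$ is empty.

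Let $\mathcal I=\{i\}$. As $\alpha_n\to0$, for almost all pairs of points in the limit disk at which $\chi_i^\infty$ has the same value, it also has this value at their midpoint. Let $y,y'$ be points of density one of $\{\chi_i^\infty=1\}$ and let $s>0$ be small. If $|x-\frac{y+y'}2|<s$, there is a set of $w$ of positive measure with $|w-\frac{y'-y}2|<s$ and $\chi_i^\infty(x\pm w)=1$. So $\chi_i^\infty=1$ almost everywhere near $\frac{y+y'}2$. The set of points of density one is therefore open (take $y=y'$) and midpoint convex, hence convex. The same holds for $\{\chi_i^\infty=0\}$. Thus $\chi_i^\infty$ is constant or the indicator function of a half-plane.

Let $|\mathcal I|\geq2$. Since $r_n\to0$, no two planes in $\mathcal I$ are parallel. As $\alpha_n'\to0$, the measure $T_i^\infty$ is supported in $B_4$ on the limit of the rescaled lines $\ell_{ij}$, for every $j\in\mathcal I\setminus\{i\}$. If $\mathcal I=\{i,j\}$, then $\chi_i^\infty$ and $\chi_j^\infty$ are constant on either side of this line, which is the claim. If $|\mathcal I|\geq3$, then two distinct lines $\ell_{ij},\ell_{il}$ pass within $C_0r_n$ of $z_n$, so they are not parallel. Hence $T_i^\infty$ is supported in a point and vanishes, for each $i\in\mathcal I$.

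Because $\int_\R\eta(|s|)|s|^{-1}\d s=2$, the right-hand side of \eqref{eq:limitQ} equals
\[
\Big(\int_\ell\zeta\d\H^1\Big)\Big(\sum_{i,j}k_ik_j\,\tau\cdot H^\infty_{ij}(\tau)\tau+\sum_ih_i^\infty(k_i\tau)\Big).
\]
This is non-negative. Indeed, if $k\ne0$ we apply \eqref{eq:pointwise} at the point of $P_i$, respectively $\ell_{ij}$, closest to $z_n$, and use the uniform continuity of the coefficients. We have reached a contradiction to $Q_n\leq-\delta^2/C$.

{\bf Step 4. Conclusion.} We use \eqref{eq:oneball} for $r\leq r_\delta$ and \eqref{eq:rough} for $r>r_\delta$. By \eqref{eq:iso} and \eqref{eq:carleson},
\[
\frac1{|\log\eps|}\int_\eps^1\int_{\R^3}Q_{z,r}\frac{\d z}{r^3}\frac{\d r}r\geq-C\delta M-\frac{C\,(C_\delta+|\log r_\delta|)}{|\log\eps|}M .
\]
Since the $h_i$ are uniformly continuous on $P_i\times[0,t_*]\times S_i$, the left-hand side differs from $I^\eps[H]+\sum_i\int h_i\d\omega_i$ by $o(1)M$. As $\delta$ is arbitrary, the theorem follows.
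\end{proof}

\section{Convergence of the evolution equations}\label{sec:evolution}

\subsection{The regularized flow}

Let $m_i:S_i\to(0,\infty)$ be smooth drag coefficients; they may distinguish edge from screw orientations. Let $g_i(x,t)$ be smooth functions on $P_i\times[0,t_*]$ with compact support. They represent an applied stress of order $|\log\eps|$, the scaling suggested in \cite[Section 6]{FGW}. The anisotropic curvature of a curve with arclength parameter $s$ is $\varkappa_\phi:=-\tau^\perp\cdot\partial_s\big(\nabla\phi(\tau)\big)$. The law for the velocity $v_i$ of $\partial A_i$ in direction $\tau^\perp$ is
\begin{equation}\label{eq:DDD}
m_i(\tau)\,v_i=g_i+F_i^{PK,\eps}-\varkappa_{\phi_i}.
\end{equation}
Curves moving by this law may change their topology, so we use a weak formulation similar to that of \cite{HL}.

\begin{definition}\label{def:weak}
Let $A_i^0\subset P_i$ be bounded open sets with Lipschitz boundary. A \emph{weak solution} of \eqref{eq:DDD} with initial datum $A^0$ consists of
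\begin{itemize}
\item functions $\chi_i\in C([0,t_*];L^1(P_i;\{0,1\}))$ with $\chi_i(0)=1_{A_i^0}$,
\item measurable families $\omega_i(t)$ of essentially bounded mass such that $(\chi(t),\omega(t))$ is a configuration for almost every $t$, and
\item velocities $v_i\in L^2(\mathrm d\omega_i\d t)$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(W1)] If $\vartheta$ and $\partial_t\vartheta$ are continuous with compact support in $P_i\times[0,t_*]$, then for every $t$
\[
\int_{P_i}\chi_i\vartheta\d\H^2\Big|_0^t=\int_0^t\Big(\int_{P_i}\chi_i\,\partial_t\vartheta\d\H^2+\int\vartheta\,v_i\d\omega_i\Big)\d t' .
\]
\item[(W2)] For almost every $t$, every $i$ and every $V\in C_c^\infty(P_i;\Pi_i)$,
\[
\int\big(m_iv_i-g_i-F_i^{PK,\eps}\big)V\cdot\tau^\perp+\nabla\phi_i(\tau)\cdot\nabla V\tau\d\omega_i=0 .
\]
\item[(W3)] For almost every $t$,
\[
\E_\eps(\chi(t),\omega(t))+\sum_i\int_0^t\!\!\int\big(m_iv_i^2-g_iv_i\big)\d\omega_i\d t'\leq\E_\eps(A^0).
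\]
\end{enumerate}
\end{definition}

Classical solutions are weak solutions, with equality in (W3). The next theorem is proved in Appendix \ref{app:existence}.

\begin{theorem}\label{thm:existence}
For every $0<\eps<1$, every $t_*>0$ and every initial datum $A^0$, there exists a weak solution of \eqref{eq:DDD} on $[0,t_*]$.
\end{theorem}

\subsection{The line-tension flow}

At a node on $\ell_{ij}$, we orient $e$ so that it points away from the junction, and denote by $u_i,u_j$ the unit tangents of the free arcs, pointing away from the node. On the junction, $\Gamma_i$ and $\Gamma_j$ have tangents $k_ie$ and $k_je$ with $k_i,k_j\in\{\pm1\}$. Its line energy $\Phi(k,e)$ is $\Phi_{ij}^+$ if $k_i=k_j$, and $\Phi_{ij}^-$ otherwise.

\begin{definition}\label{def:flow}
A \emph{regular line-tension flow} is a family of regular networks $A(t)=\Psi_t(A(0))$, $t\in[0,t_*]$, where $\Psi_t$ is the flow of a smooth, compactly supported, time-dependent tangential field $V$, such that
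\begin{align}
m_i(\tau)\,V\cdot\tau^\perp&=g_i-\varkappa_{\Phi_i}&&\text{on the free arcs of }\Gamma_i(t),\label{eq:limit}\\
\nabla\Phi_i(u_i)\cdot e+\nabla\Phi_j(u_j)\cdot e&=\Phi(k,e)&&\text{at every node.}\label{eq:herring}
\end{align}
\end{definition}

\begin{remark}
The field $V$ only expresses that the arcs move smoothly up to their end points. Near a node, choose affine coordinates $(s,y_i,y_j)$, with $s$ along $e$, such that $P_i=\{y_j=0\}$ and $P_j=\{y_i=0\}$. The arcs are graphs $s=\gamma_i(y_i,t)$ and $s=\gamma_j(y_j,t)$, and one can take $V=\big(\partial_t\gamma_i(y_i,t)+\partial_t\gamma_j(y_j,t)-\partial_t\gamma_i(0,t)\big)e$. Crossings are treated likewise, and the local fields are glued by a partition of unity. In these coordinates \eqref{eq:limit} is uniformly parabolic, and by (H1) the linearization of \eqref{eq:herring} is a Kirchhoff condition with positive weights. The local solvability of such problems is a matter of classical parabolic theory, cf.\ \cite{BR}, and is not used below.

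For an example, take $\C=\mathrm{id}$, $\phi_i(p)=c_0|p|$ and $|b_1|=|b_2|=|b_1+b_2|=1$. Let $A_1,A_2$ be two circular segments of radius $R$ over a common chord in $\ell_{12}$, with $k_1=k_2$. They form a stationary flow if $g_i=(\frac1{4\pi}+c_0)/R$ on the arcs and $u_i\cdot e=\frac{1+8\pi c_0}{2+8\pi c_0}$.
\end{remark}

We can now state the main result.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $A(t)$, $t\in[0,t_*]$, be a regular line-tension flow. Let $(\chi^\eps,\omega^\eps,v^\eps)$ be any weak solutions of \eqref{eq:DDD} whose initial data satisfy
\begin{equation}\label{eq:prepared}
1_{A_i^{0,\eps}}\to1_{A_i(0)}\ \text{ in }L^1(P_i),\qquad\limsup_{\eps\to0}\E_\eps(A^{0,\eps})\leq\E(A(0)).
\end{equation}
Then the slipped regions, the energies and the velocities converge: as $\eps\to0$, for every $i$,
\begin{gather*}
\sup_{t\in[0,t_*]}\|\chi_i^\eps(t)-1_{A_i(t)}\|_{L^1(P_i)}\to0,\qquad
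\esssup_{t\in[0,t_*]}\big|\E_\eps(\chi^\eps(t),\omega^\eps(t))-\E(A(t))\big|\to0,\\
\int_0^{t_*}\!\!\int|v_i^\eps-V\cdot\tau^\perp|^2\d\omega_i^\eps\d t\to0 .
\end{gather*}
Condition \eqref{eq:prepared} holds in particular for $A^{0,\eps}=A(0)$.
\end{theorem}

\subsection{Calibrations}

Fix a regular line-tension flow. Let $Z_i(t)\subset P_i\times S_i$ be the closure of the set of pairs $(x,\tau(x))$, where $x$ is a free point of $\Gamma_i(t)$, and let
\[
d_i(x,t,\tau):=\min\{\dist((x,\tau),Z_i(t)),1\}.
\]
Given fields $X_i:P_i\times[0,t_*]\to\Pi_i$, we consider the excess density
\[
D(x,t,k,p):=\Phi(k,p)-\sum_ik_iX_i(x,t)\cdot p .
\]
For single dislocations we write $D_i(x,t,p):=\Phi_i(p)-X_i\cdot p$; by evenness this covers both signs of $k_i$. The derivative along the flow of $V$ is the operator
\[
\L:=\partial_t+V\cdot\nabla_x+(\nabla Vp)\cdot\nabla_p,
\]
so that
\begin{equation}\label{eq:LD}
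\L D=\nabla_p\Phi(k,p)\cdot\nabla Vp-\sum_ik_i(\partial_tX_i+L_VX_i)\cdot p .
\end{equation}

\begin{proposition}\label{prop:calibration}
There are compactly supported fields $X_i$, smooth in $t$ with values in $C^{1,1}(P_i;\Pi_i)$, such that for all $t$:
\begin{enumerate}
\item[(X1)] $D\geq0$ on all straight dislocations, and $D=0$ on those determined by the network $A(t)$;
\item[(X2)] $D_i\geq c\,d_i^2$ on $P_i\times S_i$;
\item[(X3)] $|\L D|\leq CD$ on all straight dislocations;
\item[(X4)] $|g_i-\curl_iX_i-m_i(\tau)V\cdot\tau^\perp|\leq Cd_i$ on $P_i\times S_i$.
\end{enumerate}
\end{proposition}

The proof is given in Appendix \ref{app:calibration}. The \emph{relative energy} of a configuration at time $t$ is
\[
\D_\eps:=\E_\eps(\chi,\omega)-\sum_iT_i(X_i(\cdot,t)).
\]
Fix a ball $B_R$ containing all the sets $\overline{A_i(t)}$ and the supports of $V$ and $X_i$, and put
\[
\Sigma_i(t):=\Gamma_i(t)\cup(\Lambda_i\cap\overline{B_R}),\qquad\sigma_i(x,t):=\min\{\dist(x,\Sigma_i(t)),1\}^2 .
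\]

The calibration knows the correct force on the free arcs by (X4), but not on the junctions. The resulting error will be removed with a cut-off near the lines. For $\delta>0$ let $\theta_i:=(1-\dist(\cdot,\Lambda_i)/\delta)_+$. We abbreviate $q_i:=g_i-\curl_iX_i$ and $V_\perp:=V\cdot\tau^\perp$, and define
\[
f_i(x,t,\tau):=\frac{\big((1-\theta_i)q_i-m_iV_\perp\big)^2}{2m_i}-\theta_i\,q_iV_\perp .
\]

\begin{proposition}\label{prop:static}
There are $c,C_1,\delta_0>0$ with the following property. For fixed $0<\delta\leq\delta_0$ and $M_0>0$, we have, as $\eps\to0$,
\begin{gather}
c\sum_i\int\sigma_i\d\omega_i\leq\D_\eps+o(1),\label{eq:coercive}\\
\delta\E_\eps[V]-\sum_iT_i(\partial_tX_i+L_VX_i)+\sum_i\int f_i\d\omega_i\leq C_1\D_\eps+C_1\delta+o(1),\label{eq:stress}
\end{gather}
uniformly in $t$ and in all configurations of mass at most $M_0$.
\end{proposition}

\begin{proof}
{\bf Step 1. Proof of \eqref{eq:coercive}.} We apply Theorem \ref{thm:lower} with $H=K$ and $h_i=\phi_i(p)-X_i\cdot p-c\,\sigma_i|p|$. This function is convex for small $c$ by (H1). By \eqref{eq:symbols}, the left-hand side of \eqref{eq:pointwise} is $D-c\sum_i|k_i|\sigma_i$. For single dislocations it is non-negative by (X2), as $\sigma_i\leq d_i^2$. For double dislocations, either $x\in\overline{B_R}$ and $\sigma_i=\sigma_j=0$, or $D=\Phi$ is bounded below by a positive constant. Proposition \ref{prop:scales} now gives \eqref{eq:coercive}.

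{\bf Step 2. A null Lagrangian.} At each node or crossing of $\Gamma_i(t)$ the free arc is transversal to the line through that point. Multiplying a normal vector of this line in $\Pi_i$ by a bump function which follows the point, and summing over all such points, we obtain a smooth, compactly supported field $Y_i(x,t)$. We can arrange that the support of each bump stays away from all other lines, and that $Y_i\cdot\tau\geq1$ in a neighborhood of $Z_i(t)\cap(\Lambda_i\times S_i)$ whose size does not depend on $t$. Outside this neighborhood, $d_i$ is bounded below by a positive constant on $\{\dist(x,\Lambda_i)\leq\delta_0\}$, provided $\delta_0$ is small. Hence (X2) implies
\[
\theta_i\leq CD_i+\theta_iY_i\cdot\tau .
\]
By (X4) and (X2) we also have $f_i\leq CD_i+C\theta_i$. So there is $C_2$, independent of $\delta$, with
\begin{equation}\label{eq:fbound}
f_i-C_2\,\theta_iY_i\cdot\tau\leq CD_i\qquad\text{on }P_i\times S_i .
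\end{equation}
On the support of each bump, $Y_i$ is normal to the line and $\theta_i$ depends on the normal coordinate only. Therefore $\curl_i(\theta_iY_i)=\theta_i\curl_iY_i$, and \eqref{eq:stokes} gives
\begin{equation}\label{eq:null}
|T_i(\theta_iY_i)|\leq C\delta .
\end{equation}

{\bf Step 3. Proof of \eqref{eq:stress}.} We apply Theorem \ref{thm:lower} with $H=C_1K-K^V$ and
\begin{align*}
h_i(p)={}&C_1\big(\phi_i(p)-X_i\cdot p\big)-\nabla\phi_i(p)\cdot\nabla Vp+(\partial_tX_i+L_VX_i)\cdot p\\
&-|p|\,f_i\big(p/|p|\big)+C_2\,\theta_iY_i\cdot p .
\end{align*}
The non-linear terms other than $C_1\phi_i$ are bounded in $C^2(S_i)$, uniformly in $x,t$ and $\delta$. By (H1), $h_i$ is thus convex if $C_1$ is large. By \eqref{eq:symbols} and \eqref{eq:LD}, the left-hand side of \eqref{eq:pointwise} equals
\[
C_1D-\L D-\sum_{i:\,k_i\neq0}\big(f_i(k_i\tau)-C_2\,\theta_iY_i\cdot k_i\tau\big).
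\]
For single dislocations and large $C_1$, this is non-negative by (X3) and \eqref{eq:fbound}. For double dislocations we have $\theta_i=1$, and $V$ and $\tau$ are both parallel to $e$. So $V_\perp=0$, $f_i=0$ and $Y_i\cdot\tau=0$, and (X3) alone suffices. The conclusion of Theorem \ref{thm:lower}, Proposition \ref{prop:scales} and \eqref{eq:null} yield \eqref{eq:stress}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The last assertion is Proposition \ref{prop:recovery}. In the first two steps we omit the index $\eps$ on the solutions.

{\bf Step 1. A priori bounds.} We have $\E_\eps\geq cM$ and $g_iv_i\leq\frac12m_iv_i^2+C$. So (W3), \eqref{eq:prepared} and Gr\"onwall's lemma show that $M(t)\leq M_0$ for almost every $t$ and that $\int_0^{t_*}\!\int v_i^2\d\omega_i\d t\leq C$, uniformly for small $\eps$. Then (W1) gives
\begin{equation}\label{eq:holder}
\|\chi_i(t)-\chi_i(t')\|_{L^1}\leq C|t-t'|^{1/2}.
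\end{equation}
By (X1) and \eqref{eq:stokes},
\begin{equation}\label{eq:calibrated}
\E(A(t))=\sum_i\int_{A_i(t)}\curl_iX_i\d\H^2 .
\end{equation}
Thus \eqref{eq:prepared} implies that the relative energy $\D_\eps(0)$ of the initial datum is at most $o(1)$.

{\bf Step 2. The relative energy inequality.} We subtract (W1) with $\vartheta=\curl_iX_i$ from (W3). For almost every $t$ this gives
\[
\D_\eps(t)\leq\D_\eps(0)+\sum_i\int_0^t\Big(\int\big(q_iv_i-m_iv_i^2\big)\d\omega_i-T_i(\partial_tX_i)\Big)\d t' .
\]
The function $\theta_iq_i$ and its time derivative are bounded and supported in a set of area $O(\delta)$. So (W1) with $\vartheta=\theta_iq_i$ shows that $\int_0^t\!\int\theta_iq_iv_i\d\omega_i\d t'=O(\delta)$, and we may replace $q_i$ by $(1-\theta_i)q_i$ at this cost. Next we add the identity
\[
0=\sum_i\int(m_iv_i-g_i)V_\perp\d\omega_i+\delta\E_\eps[V],
\]
which follows from (W2). The terms under $\int\cdot\d\omega_i$ then satisfy
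\begin{align*}
&(1-\theta_i)q_iv_i-m_iv_i^2+(m_iv_i-g_i)V_\perp\\
&\quad=-m_i(v_i-V_\perp)^2+\big((1-\theta_i)q_i-m_iV_\perp\big)(v_i-V_\perp)-(\curl_iX_i+\theta_iq_i)V_\perp\\
&\quad\leq-\frac{m_i}2(v_i-V_\perp)^2+f_i-\curl_iX_i\;V_\perp .
\end{align*}
By \eqref{eq:cartan}, the last term integrates to $-T_i(L_VX_i)$. We have thus produced the left-hand side of \eqref{eq:stress}, and obtain
\[
\D_\eps(t)+\frac12\sum_i\int_0^t\!\!\int m_i(v_i-V_\perp)^2\d\omega_i\d t'\leq C_1\int_0^t\D_\eps\d t'+C\delta+o(1).
\]
Here $C$ and $C_1$ do not depend on $\delta$, and $\D_\eps\geq-o(1)$ by \eqref{eq:coercive}. We apply Gr\"onwall's lemma and let first $\eps\to0$, then $\delta\to0$. This proves the convergence of the velocities, and that
\begin{equation}\label{eq:Dzero}
\esssup_t|\D_\eps(t)|\to0,\qquad\sup_t\int\sigma_i(\cdot,t)\d|T_i^\eps(t)|\to0 .
\end{equation}
The second statement follows from \eqref{eq:coercive} for almost every $t$, and extends to every $t$ by \eqref{eq:holder} and lower semicontinuity.

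{\bf Step 3. Identification of the limit.} By the perimeter bound and \eqref{eq:holder}, every sequence $\eps\to0$ has a subsequence along which $\chi_i^\eps\to\chi_i$ in $C([0,t_*];L^1_{\rm loc})$. By \eqref{eq:Dzero}, $\chi_i(t)$ is locally constant outside the null set $\Sigma_i(t)=\Psi_t(\Sigma_i(0))$. Hence $\chi_i(t)\circ\Psi_t$ is equal to $0$ or to $1$ on each component of $P_i\setminus\Sigma_i(0)$. By continuity in time, this value does not depend on $t$. As $\chi_i(0)=1_{A_i(0)}$, we conclude that $\chi_i(t)=1_{A_i(t)}$ and that the whole family converges.

No area is lost at infinity. Indeed, let $\vartheta$ be a smooth cut-off which is $0$ on $B_{R+1}$ and $1$ outside $B_{R+2}$. The Sobolev inequality in the plane gives
\[
\|\vartheta\chi_i^\eps\|_{L^2}\leq C\int\sigma_i\d|T_i^\eps|+C\int\chi_i^\eps|\nabla\vartheta|\d\H^2\to0
\]
uniformly in $t$, and $\chi_i^\eps=(\chi_i^\eps)^2$. Finally, $\E_\eps=\D_\eps+\sum_i\int\chi_i^\eps\curl_iX_i\d\H^2$, so the energies converge by \eqref{eq:Dzero} and \eqref{eq:calibrated}. \qed

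\section{Discussion of Results}\label{sec:discussion}

Theorem \ref{thm:main} shows that the elastic interaction alone keeps a junction bound and produces the force balance \eqref{eq:herring}. The limit does not depend on the mollifier, nor on the fine structure of the solutions near the nodes. The theorem has the following limitations.

\begin{itemize}
\item The core energy does not vanish in the limit. It may be arbitrarily small, and it has a natural meaning if $\eps$ is larger than the lattice spacing: the choice $\phi_i=c_0\psi(b_i,\cdot)$ accounts for the self-energy of each line between the radii $\eps^{1+c_0}$ and $\eps$. We do not treat a core energy of relative size $|\log\eps|^{-1}$. The drag acts on the full length of the curves, including oscillations at scale $\eps$, which the elastic energy does not detect to leading order. The core energy is what controls them in our proof.

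\item The convergence holds up to the first time at which the limiting network ceases to be regular. The nucleation of a junction in a collision and the moment at which it breaks are not covered. We also stop when a free arc becomes tangent to the trace of another slip plane. This last restriction comes from our use of a single tangential field $V$, and we expect it to be technical.

\item Each dislocation stays in its plane and the crystal fills the whole space. Climb, cross slip, junctions of three or more loops and free surfaces are excluded. In particular, the results of \cite{FGW} on non-planar curves in bounded domains are not contained in ours.

\item The compactness argument in Theorem \ref{thm:lower} gives no rate of convergence.
\end{itemize}

\appendix

\section{Existence of weak solutions}\label{app:existence}

As in \cite{Hudson,FGW}, a regularized dissipation turns the flow into an ordinary differential equation in a Banach space. We then remove the regularization.

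\begin{proof}[Proof of Theorem \ref{thm:existence}]
{\bf Step 1. Regularized dissipation.} Parametrize each $\partial A_i^0$ by arclength over a finite union of circles. Let $\mathcal U$ be the open set of $W^{1,\infty}$-maps $\gamma=(\gamma_i)$ from these circles into the planes $P_i$ for which $|\gamma_i'|$ is bounded away from $0$. For $\gamma\in\mathcal U$, let $\omega_i$ be the image of $|\gamma_i'|\d s$ under $(\gamma_i,\gamma_i'/|\gamma_i'|)$. This defines $T_i$, $F_i^{PK,\eps}$ and, through \eqref{eq:W}, a $C^1$-function $\E_\eps(\gamma)\geq cM$.

Let $\mathcal V:=\bigoplus_iH^4(P_i;\Pi_i)$, which embeds into $C^2_b$. For $\lambda>0$, the Lax-Milgram lemma provides a unique $u=u(\gamma,t)\in\mathcal V$ such that, with $v_i:=u_i\cdot\tau^\perp$,
\begin{equation}\label{eq:LM}
\lambda\langle u,V\rangle_{\mathcal V}+\sum_i\int\big(m_iv_i-g_i-F_i^{PK,\eps}\big)V_i\cdot\tau^\perp+\nabla\phi_i(\tau)\cdot\nabla V_i\tau\d\omega_i=0
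\end{equation}
for all $V\in\mathcal V$. The linear and bilinear forms in \eqref{eq:LM} are locally Lipschitz in $(\gamma,t)$, and so is $u$. Hence $\partial_t\gamma_i=u_i(\gamma,t)\circ\gamma_i$ has a local solution in $\mathcal U$. The choice $V=u$ gives
\[
\frac{\d}{\d t}\E_\eps(\gamma)+\lambda\|u\|_{\mathcal V}^2+\sum_i\int\big(m_iv_i^2-g_iv_i\big)\d\omega_i=0 .
\]
By Gr\"onwall's lemma, $\sup_tM$, $\int\lambda\|u\|^2_{\mathcal V}\d t$ and $\iint v_i^2\d\omega_i\d t$ are bounded independently of $\lambda$. In particular $\int\|u\|_{C^2}\d t<\infty$. Since $\partial_t\gamma_i'=\nabla u_i\,\gamma_i'$, the solution has a limit in $\mathcal U$ at the end of any interval of existence. It therefore exists on $[0,t_*]$. The curves bound the images of $A_i^0$ under the flows of the $u_i$. Thus we obtain configurations $(\chi^\lambda,\omega^\lambda)$ and velocities $v^\lambda$ which satisfy (W1) and (W3).

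{\bf Step 2. The limit $\lambda\to0$.} The estimate \eqref{eq:holder} holds uniformly in $\lambda$. Along a subsequence, $\chi_i^\lambda\to\chi_i$ in $C([0,t_*];L^1_{\rm loc})$, and $\chi_i$ satisfies \eqref{eq:holder} as well. Moreover, $\omega_i^\lambda(t)\d t$ converges locally weakly to a measure $\omega_i(t)\d t$ with essentially bounded mass. By the lower semicontinuity theorem for functionals of measures \cite[Theorem 2.34]{AFP}, a further subsequence satisfies $v_i^\lambda\omega_i^\lambda\d t\rightharpoonup v_i\,\omega_i\d t$, and for every $t$
\[
\int_0^t\!\!\int m_iv_i^2\d\omega_i\d t'\leq\liminf_{\lambda\to0}\int_0^t\!\!\int m_i(v_i^\lambda)^2\d\omega^\lambda_i\d t'.
\]
The relations \eqref{eq:stokes} and (W1) are linear and pass to the limit. Since $K^\eps$ is smooth and decays at infinity with its derivatives, the forces $F_i^{PK,\eps}$ converge locally uniformly in space and time. The first term in \eqref{eq:LM} is $O(\sqrt\lambda)$ in $L^2(0,t_*)$. This gives (W2), first for a countable dense set of fields and then for all.

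The work of $g_i$ converges by (W1). The energy $W_\eps$ is lower semicontinuous by Fatou's lemma in Fourier variables. The core energy is lower semicontinuous after integration against a non-negative function of time. Hence (W3) holds for almost every $t$.
\end{proof}

\section{Construction of the calibration}\label{app:calibration}

\begin{proof}[Proof of Proposition \ref{prop:calibration}]
We shall use two consequences of \eqref{eq:convex} and the evenness of $\Phi_i$. If $u\in S_i$ is not parallel to $e$, then
\begin{equation}\label{eq:interior}
|\nabla\Phi_i(u)\cdot e|<\Phi_i(e).
\end{equation}
If $|a|<\Phi_i(e)$, then the vector $\Xi_i(a):=\frac a{\Phi_i(e)}\nabla\Phi_i(e)$ satisfies
\begin{equation}\label{eq:Xi}
\Xi_i(a)\cdot e=a,\qquad\Xi_i(a)\cdot\tau<\Phi_i(\tau)\quad\text{for all }\tau\in S_i .
\end{equation}

{\bf Step 1. Local fields.} Let $x_0\in\Gamma(0)$. The point $\Psi_t(x_0)$ has the same type for all $t$. In a ball around it, whose small radius does not depend on $t$, we construct fields which satisfy (X1), (X2) and the following condition:
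\begin{itemize}
\item[(X5)] for each double multiplicity $k$, the function $D(\cdot,\cdot,k,e)$ on $\ell_{ij}$ is either identically zero or bounded below by a positive constant.
\end{itemize}

\emph{Free points not on a line.} The ball meets only one plane $P_i$. Let $d$ be the distance to $\Gamma_i(t)$ and $\bar\tau$ the tangent at the closest point. For $X_i:=(1-d^2)\nabla\Phi_i(\bar\tau)$ we have
\[
D_i=(1-d^2)\big(\Phi_i(\tau)-\nabla\Phi_i(\bar\tau)\cdot\tau\big)+d^2\,\Phi_i(\tau),
\]
and (X1), (X2) follow from \eqref{eq:convex}.

\emph{Nodes.} Let $\nu_i\in S_i$ be normal to $e$ with $u_i\cdot\nu_i>0$, and use coordinates $(s,y)$ along $(e,\nu_i)$ in $P_i$, with $\ell_{ij}=\{y=0\}$. The free arc of $\Gamma_i(t)$ is a graph $s=\gamma_i(y,t)$, $y\geq0$, which we extend smoothly to $y<0$. Let $\bar\tau_i(y,t)$ be its oriented tangent at height $y$, so that $\bar\tau_i(0,t)=k_iu_i$. With $y_-:=\max\{-y,0\}$, define
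\begin{equation}\label{eq:Xnode}
X_i:=\nabla\Phi_i(\bar\tau_i(y,t))-\varrho\,k_i\nu_i,\qquad\varrho:=(s-\gamma_i(y,t))^2+y_-^2,
\end{equation}
and define $X_j$ in the same way. Then $D_i=0$ on $Z_i(t)$. By transversality, $k_i\nu_i\cdot\bar\tau_i\geq c'>0$. So in a small ball \eqref{eq:convex} gives
\[
D_i\geq c|\tau-\bar\tau_i|^2+\varrho\,\big(c'-|\tau-\bar\tau_i|\big)\geq c''\big(|\tau-\bar\tau_i|^2+\varrho\big),
\]
which implies (X2).

On $\ell_{ij}$, the component $a_i:=X_i\cdot e=k_i\nabla\Phi_i(u_i)\cdot e$ does not depend on $s$, and $|a_i|<\Phi_i(e)$ by \eqref{eq:interior}. The force balance \eqref{eq:herring} says precisely that
\[
k_ia_i+k_ja_j=\Phi(k,e).
\]
So $D(\cdot,\cdot,k,e)\equiv0$ and $D(\cdot,\cdot,-k,e)=2\Phi(k,e)>0$. It also shows that $\Phi(k,e)<\Phi_i(e)+\Phi_j(e)$. By \eqref{eq:parallelogram}, the two remaining multiplicities $k'=\pm(k_i,-k_j)$ then satisfy
\[
\Phi(k',e)>\Phi_i(e)+\Phi_j(e)>|a_i|+|a_j|,
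\]
so that $D>0$ for them. This proves (X1) and (X5).

\emph{Junction points.} Let $e,k,a_i,a_j$ be the quantities just defined at one end point of the junction at time $0$. We take the constant fields $X_i:=\Xi_i(a_i)$ and $X_j:=\Xi_j(a_j)$. By \eqref{eq:Xi}, $D_i$ and $D_j$ are positive, and for double dislocations $D$ has the same values as at that node.

\emph{Crossings.} Suppose that $\Gamma_i$ crosses $\ell_{ij}$. Define $X_i$ by \eqref{eq:Xnode} without the term $y_-^2$ and with $k_i$ replaced by the sign of $\bar\tau_i\cdot\nu_i$. Again (X2) holds for $D_i$, and $a_i(t):=X_i\cdot e$ is constant along $\ell_{ij}$ with $|a_i|<\Phi_i(e)$. Assume that $\Phi_{ij}^+\leq\Phi_{ij}^-$, and put
\[
a_j:=-\frac{\Phi_j(e)}{\Phi_i(e)}\,a_i,\qquad X_j:=\Xi_j(a_j).
\]
Then $|a_j|<\Phi_j(e)$, so $D_j>0$. By (H2) and \eqref{eq:parallelogram},
\[
|a_i+a_j|=|\Phi_i(e)-\Phi_j(e)|\,\frac{|a_i|}{\Phi_i(e)}<\Phi_{ij}^+,\qquad|a_i-a_j|<\Phi_i(e)+\Phi_j(e)\leq\Phi_{ij}^- .
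\]
Hence $D>0$ for all double dislocations. If $\Phi_{ij}^+>\Phi_{ij}^-$, we reverse the sign of $a_j$.

All strict inequalities above are uniform in $t$ by compactness.

{\bf Step 2. Gluing.} Each $x_0\in\Gamma(0)$ has a neighborhood whose image under $\Psi_t$ lies in the ball of Step 1 for all $t$. Choose a finite smooth partition of unity $(\zeta_\alpha)_{\alpha\geq0}$ on $\R^3$ such that $\zeta_0$ vanishes near $\Gamma(0)$ and the other functions are subordinate to these neighborhoods. Let $X^\alpha_i$ be the corresponding local fields, let $X_i^0:=0$, and set
\[
X_i:=\sum_\alpha(\zeta_\alpha\circ\Psi_t^{-1})\,X_i^\alpha .
\]
Since $D$ is affine in $X$, we have $D=\sum_\alpha(\zeta_\alpha\circ\Psi_t^{-1})D^\alpha$, and $D^0=\Phi\geq c$. So (X1) and (X2) hold.

{\bf Step 3. Proof of (X3).} For double dislocations, $\L$ is tangent to the set $\{x\in\ell_{ij},\ p\parallel e\}$. By (X5), either $D^\alpha\equiv0$ and $\L D^\alpha=0$, or $D^\alpha\geq c$. In both cases $|\L D^\alpha|\leq CD^\alpha$. As $\L(\zeta_\alpha\circ\Psi_t^{-1})=0$, the estimate carries over to $D$.

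For single dislocations, $D_i$ is smooth for $p\neq0$ except for terms of the form $y_-^2$ times a smooth function. Since $V$ is tangent to the lines, $V\cdot\nabla y$ is a smooth multiple of $y$. Hence $\L D_i$ has the same form, and is of class $C^{1,1}$ in $(x,p)$. The flow of $V$ transports the free arcs and their tangent directions. So $\L$ is tangent to the set
\[
\{(x,t,p)\mid(x,p/|p|)\in Z_i(t)\},
\]
on which $D_i$ attains its minimum $0$, and thus $\nabla_{x,p}D_i=0$. Away from the nodes it follows that $\L D_i=0$ and
\[
\nabla_{x,p}\L D_i=\L\nabla_{x,p}D_i+[\nabla_{x,p},\L]D_i=0
\]
on this set, because the commutator contains only first derivatives in $(x,p)$. By continuity both identities extend to the nodes. Taylor's formula and (X2) give $|\L D_i|\leq Cd_i^2\leq CD_i$.

{\bf Step 4. Proof of (X4).} On $Z_i(t)$, the identities $\nabla_pD_i=0$ and $\nabla_xD_i=0$ read $X_i=\nabla\Phi_i(\tau)$ and $(\nabla X_i)^T\tau=0$. Consequently, on the free arcs,
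\[
\curl_iX_i=\tau\cdot\partial_{\tau^\perp}X_i-\tau^\perp\cdot\partial_\tau X_i=-\tau^\perp\cdot\partial_s\big(\nabla\Phi_i(\tau)\big)=\varkappa_{\Phi_i}.
\]
By \eqref{eq:limit}, the bounded Lipschitz function $g_i-\curl_iX_i-m_i(\tau)V\cdot\tau^\perp$ vanishes on $Z_i(t)$, which is (X4).
\end{proof}

\end{document}
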